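\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\GG{{\mathcal G}}
\def\cA{{\mathcal A}}
\def\cS{{\mathcal S}}
\def\cZ{{\mathcal Z}}
\def\GL{{\rm GL}}
\def\Gal{{\rm Gal}}
\def\Disc{{\rm Disc}}
\def\Cl{{\rm Cl}}
\def\Hom{{\rm Hom}}
\def\Aut{{\rm Aut}}
\def\Out{{\rm Out}}
\def\diag{{\rm diag}}
\def\e{{\epsilon}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\title{Counting Galois fields beyond the class number bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there are $O_n(X^{n^{-3/4+o(1)}})$ Galois number fields of degree $n$ and discriminant at most $X$. The best previous exponent had order $n^{-1/2}$, a limit imposed by the known bounds on class groups. We pass this limit by showing that individual eigenspaces of class group torsion are bounded by a power of the discriminant that tends to $0$ with the degree.
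\end{abstract}

\section{Introduction}

A basic problem in arithmetic statistics is to bound the number of fields with a prescribed Galois group. For example, the main step in Shankar and Tsimerman's error term for $S_5$-fields \cite{ST} is a bound for the quintic fields with smaller group. That bound rests on Bhargava's parametrization of quintic rings, and no such parametrization is available for a general group.

A form of the problem that involves every finite group is to bound the number $N_n^{\Gal}(X)$ of Galois extensions of $\Q$ of degree $n$ and absolute discriminant at most $X$. Malle's conjecture \cite{Ma} predicts $N_n^{\Gal}(X)\ll X^{2/n+\e}$. Ellenberg and Venkatesh \cite{EV1} obtained the exponent $3/8+\e$ for $n\geq5$, and Lemke Oliver \cite{LO1} obtained $3.05/\sqrt n$. He remarks that an exponent $O(n^{-1/2-\delta})$ is not known even for the groups $\F_p\rtimes\F_p^\times$, and that it would require substantial progress on torsion in class groups. We obtain such an exponent for all groups and every $\delta<1/4$.

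Throughout, $c$ denotes a positive absolute constant, not always the same, and $\Pi_R$ denotes the Galois group of the maximal extension of $\Q$ unramified at all primes not dividing the positive integer $R$.

\begin{theorem}\label{main}
For every group $G$ of order $n\geq2$, we have
$\#\Hom(\Pi_R,G)\ll_n R^{\,c\,n^{1/4}(\log n)^{5/2}}$. Consequently,
$$N_n^{\Gal}(X)\ll_n X^{\,c\,(\log n)^{5/2}/n^{3/4}}.$$
\end{theorem}

The corresponding result on class groups is the following.

\begin{theorem}\label{class}
Let $K/\Q$ be Galois of degree $n\geq2$ with group $\Gamma$. Let $M$ be a finite $\Z[\Gamma]$-module of exponent $\ell$ that is generated by one element. Then
$$\#\Hom_\Gamma(\Cl_K,M)\ll_{n,|M|}|\Disc(K)|^{\kappa},\qquad
\kappa=c\,(\log n\ell)^{3/2}\sqrt{\frac{\log (n|M|)}{n}}.$$
\end{theorem}

For instance, if $K$ is cyclic of degree $p-1$, then $\Cl_K[p]$ is a sum of $p-1$ eigenspaces. By Theorem \ref{class}, the sum of any $j$ of them has size
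$$\ll_p|\Disc(K)|^{\,c\,(\log p)^2\sqrt{j/p}}.$$
For comparison, the class number bound gives the exponent $\frac12+\e$. The savings in \cite{BSTTTZ}, and in \cite{EV2} and \cite{FSW} under hypotheses on zeros of $L$-functions, are $O(1/n)$. Those results bound all of $\Cl_K[\ell]$, for which Theorem \ref{class} gives no improvement.

Both theorems follow from a bound for Galois cocycles. Let $\mu_\ell\wr S_d$ be the group of $d\times d$ monomial matrices whose nonzero entries are $\ell$th roots of unity, and let $\GG$ be a subgroup that is stable under $\Gal(\overline\Q/\Q)$. Let $\cZ(\GG,R)$ be the set of continuous maps $a:\Gal(\overline\Q/\Q)\to\GG$ that satisfy $a_{\sigma\tau}=a_\sigma\,\sigma(a_\tau)$ and are trivial on every inertia group above every prime $p\nmid R$. When $\ell=1$, this set is $\Hom(\Pi_R,\GG)$.

\begin{theorem}\label{cocycle}
We have $\#\cZ(\GG,R)\ll_{d,\ell}R^{\kappa}$, where
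$\kappa=c\,(\log 2d\ell)^{3/2}\sqrt{d\log(2\ell|\GG|)}$.
\end{theorem}

All three theorems are unconditional, and only Theorem \ref{main} uses the classification of finite simple groups. We do not reach Malle's exponent. The results concern large degree, and give nothing new for quintic fields.

\subsection{Sketch of the argument}

A cocycle twists a representation $\C^N$ of $\GG$ into a lattice $\Lambda$, and is determined by a general vector $x\in\Lambda$. The method of \cite{EV1}, \cite{C}, \cite{LOT} and \cite{LO2} takes $x$ short and records the values at $x$ of $N$ invariant polynomials. Each value is an integer whose size is a power of $R$, so the resulting exponent of $R$ has order at least $N$.

This ignores the fact that $x$ is large at infinity only because it is small at the ramified primes. At each place $v$ there are coordinates in which $x$ lies in a box, and the product over $v$ of the volumes of these boxes is bounded. A polynomial which, in each of these coordinate systems, involved all the coordinates equally would therefore take values of bounded height.

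The coordinate systems depend on the cocycle, but they come from a list of length $O(|\GG|)$. By concentration of measure, most polynomials are balanced in all of them at once, up to a relative error $\eta\approx\sqrt{\log|\GG|/N}$. We apply the determinant method to these polynomials. It shows that vectors $x$ which agree to relative precision $R^{-O(\eta N/k)}$ lie on a variety of dimension less than $k$. Letting $k$ decrease from $N$ to about $\log|\GG|$ costs $R^{O(\eta N\log N)}$, and invariants are needed only for the few dimensions that remain.

The determinant method is due to Bombieri and Pila \cite{BP}, and its $p$-adic form to Heath-Brown \cite{HB}. Concentration of the weights of monomials is a standard device in the proofs of Roth's theorem and the subspace theorem; see \cite{FW}. Our use of high-order vanishing is in the spirit of the method of multiplicities \cite{DKSS}.

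\subsection{Outline of the paper}

In \S2, we attach a lattice and a vector to each cocycle. In \S3, we count these vectors and prove Theorem \ref{cocycle}. In \S4, we deduce Theorem \ref{class} by Poitou--Tate duality, and then Theorem \ref{main} by induction on the group.

\section{Cocycles and their lattices}

Fix $d$, $\ell$ and $\GG$, and set
$$q=|\GG|,\qquad r=\lceil\log_2(2d\ell)\rceil,\qquad N=2dr.$$
In \S2 and \S3, implied constants may depend on $d$ and $\ell$. The set $\cZ(\GG,R)$ is finite by Hermite's theorem, so we may assume that $R$ is squarefree and large. We regard $\overline\Q$ as a subfield of $\C$, and write $|w|$ for the sum of the entries of a vector $w$ with nonnegative entries.

\subsection{A representation with invariants of low degree}

Let $\zeta\in\mu_\ell$ act on $\C^{2r}=\C^r\times\C^r$ by
$$\zeta\cdot(u_0,\dots,u_{r-1};z)=(\zeta u_0,\zeta^2u_1,\dots,\zeta^{2^{r-1}}u_{r-1};z).$$
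Then $\mu_\ell\wr S_d$ acts faithfully on $(\C^{2r})^d=\C^N$. This representation commutes with Galois conjugation. From now on we regard $\GG$ as a group of unitary matrices in $\GL_N(\Z[\mu_\ell])$.

\begin{lemma}\label{invariants}
There are $\GG$-invariant polynomials $f_1,\dots,f_N$ on $\C^N$, with integer coefficients and degree at most $4r+1$, whose Jacobian determinant is not identically zero.
\end{lemma}

\begin{proof}
Choose distinct $z_1,\dots,z_d\in\{0,1\}^r$ and put $P_i=(1,\dots,1;z_i)$. Let $u^{[j]}$ be the monomial whose exponents are the binary digits of $j$. Let $\chi_i$ be the multilinear polynomial that equals $1$ at $z_i$ and $0$ on the rest of $\{0,1\}^r$. The polynomial
$$e_i(u;z)=\frac{\chi_i(z)}{\ell}\sum_{j=0}^{\ell-1}u^{[j]}$$
has degree at most $2r$. It equals $1$ at $P_i$ and $0$ at all the other points $\zeta P_{j}$.

Let $\psi$ be an affine function on $\C^{2r}$ vanishing at $P_i$. Then
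$$(X_1,\dots,X_d)\longmapsto\sum_{j=1}^d\sum_{\zeta\in\mu_\ell}(\psi e_i^2)(\zeta X_{j})$$
is invariant under $\mu_\ell\wr S_d$, and its differential at $(P_1,\dots,P_d)$ is that of $\psi(X_i)$. So the differentials of the $\mu_\ell\wr S_d$-invariants of degree at most $4r+1$ span the cotangent space at this point. These invariants are spanned by sums of monomials over $S_d$-orbits, which have integer coefficients.
\end{proof}

\subsection{Parametrizing cocycles}

For $a\in\cZ(\GG,R)$, define
$$\Lambda_a=\{x\in\overline\Z^N: a_\sigma\,\sigma(x)=x\ \mbox{ for all }\sigma\},$$
where $\overline\Z$ is the ring of algebraic integers. This is a global form of the tuning module of Wood and Yasuda \cite{WY}. By Hilbert's Theorem 90, $\Lambda_a\otimes\overline\Q=\overline\Q^N$. All conjugates of a nonzero $x\in\Lambda_a$ have the same length, and so this length is at least $1$. Hence $\Lambda_a$ is free of rank $N$.

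Let $\det\Lambda_a$ be the determinant of a basis. Its conjugates differ from it by roots of unity. Its $p$-adic valuation $\nu_p(a)\in\Q$ is therefore the same under every embedding $\overline\Q\to\overline\Q_p$, and $|\det\Lambda_a|=\prod_pp^{\nu_p(a)}$.

We now fix a list of coordinate systems. Let $E=\Q(\mu_{4\ell q})$. The following nonsingular matrices may be chosen with entries in the ring of integers of $E$.
\begin{itemize}
\item For each of the $q$ homomorphisms $h:\mu_q\to\GG$, choose a matrix $U_h$ and a vector $w_h\in\{0,\frac1q,\dots,\frac{q-1}q\}^N$ such that $h(\zeta)=U_h\,\diag(\zeta^{-qw_{h,i}})\,U_h^{-1}$ for all $\zeta\in\mu_q$.
\item For each $g\in\GG$ with $g\bar g=1$, choose by Hilbert's Theorem 90 a matrix $U'_g$ such that $g\overline{U'_g}=U'_g$.
\end{itemize}
Call a prime {\it exceptional} if it divides $2\ell q$ or the norm of some $\det U_h$. The finite set of exceptional primes does not depend on $R$.

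\begin{lemma}\label{local}
If $p$ is exceptional, then $\nu_p(a)=O(1)$. Otherwise, for each embedding $\overline\Q\to\overline\Q_p$ there is an $h$ such that the $\overline\Z_p$-span of $\Lambda_a$ is
$$U_h\,\diag(p^{w_{h,i}})\,\overline\Z_p^N.$$
In particular $\nu_p(a)=|w_h|$. If $p\nmid R$, then $w_h=0$.
\end{lemma}

\begin{proof}
Let Galois elements act by $x\mapsto a_\sigma\sigma(x)$. The conjugates of a vector in $\Lambda_a\otimes\Q$ are $\GG$-translates of it, so if it is integral at one place above $p$, then it is integral at all of them. It follows that $\Lambda_a\otimes\Z_p$ is the set of vectors in $\overline\Z_p^N$ fixed by the decomposition group. The restriction of $a$ to this group has finitely many possibilities, which proves the first claim.

Suppose that $p$ is not exceptional, and put $\pi=p^{1/q}$. Inertia acts trivially on $E$, so the restriction of $a$ to inertia is a homomorphism. It is tame, and hence has the form $\sigma\mapsto h(\sigma(\pi)/\pi)$, with $h$ trivial if $p\nmid R$. The vector $U_h\xi$ is fixed by inertia exactly when $\xi_i\in\pi^{qw_{h,i}}\Q_p^{\rm ur}$ for all $i$. Since $U_h\in\GL_N(\Z_p^{\rm ur})$, the integral vectors fixed by inertia form the module $U_h\,\diag(\pi^{qw_{h,i}})(\Z_p^{\rm ur})^N$. By unramified descent, this module is spanned by $\Lambda_a\otimes\Z_p$.
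\end{proof}

Let $\Delta_a=\prod p^{\nu_p(a)}$, the product being over the non-exceptional primes dividing $R$. By Lemma \ref{local}, $|\det\Lambda_a|\asymp\Delta_a$. The next lemma describes $\Lambda_a$ at infinity.

\begin{lemma}\label{box}
Let $g$ be the value of $a$ at complex conjugation. There are powers of two $L_1,\dots,L_N\in[1,R]$ with $\prod L_i\ll\Delta_a$, and a nonsingular real matrix $Y_a$ with entries $O(1)$, such that the columns of
$$B_a=U'_g\,\diag(L_i)\,Y_a$$
belong to $\Lambda_a$.
\end{lemma}

\begin{proof}
The group $\Lambda'=(U'_g)^{-1}\Lambda_a$ is a lattice in $\R^N$ of covolume $\asymp\Delta_a$. Its successive minima $s_1\leq\dots\leq s_N$ satisfy $s_1\gg1$ and $\prod s_i\asymp\Delta_a$.

We first show that $s_N\ll R$. Let $B$ be a basis matrix of $\Lambda_a$. By Lemma \ref{local}, there is a positive integer $b=O(1)$ such that $bRB^{-1}$ is integral. A nonzero integer combination $\varphi$ of the rows of $B^{-1}$ satisfies $\sigma(\varphi)=\varphi a_\sigma$, so all its conjugates have the same length. This length is at least $1/(bR)$. Thus the first minimum of the lattice dual to $\Lambda'$ is $\gg1/R$, and transference gives $s_N\ll R$.

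Choose independent $v_1,\dots,v_N\in\Lambda'$ of lengths $s_1,\dots,s_N$. The matrix with columns $v_j/s_j$ has bounded entries, and its determinant has absolute value $\gg1$. Expanding repeatedly along the last column, we can order the coordinates so that all its leading principal minors have absolute value $\gg1$. Therefore, if the first $i$ coordinates of a vector are $O(s_{i+1})$, we can make them $O(s_i)$ by subtracting an integer combination of $v_1,\dots,v_i$ of length $O(s_{i+1})$.

Do this to each $v_j$ for $i=j-1,\dots,1$ in turn. The resulting vectors are independent, and for every $i$ their $i$th coordinates are $O(s_i)$. We take $L_i\asymp s_i$ and restore the order of the coordinates.
\end{proof}

\subsection{Choosing a vector}\label{vector}

A nonzero polynomial of bounded degree is nonzero at some integer point of bounded size. So there is a $t_a\in\Z^N$ of size $O(1)$ such that
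$$x_a=B_at_a\in\Lambda_a$$
has trivial stabilizer in $\GG$ and is not a zero of the Jacobian in Lemma \ref{invariants}. Since $\sigma(x_a)=a_\sigma^{-1}x_a$, the vector $x_a$ determines $a$. We also put $y_a=Y_at_a\in\R^N$, so that $x_a=O(R)$ and $y_a=O(1)$.

Partition $\cZ(\GG,R)$ according to $g$, the numbers $L_i$, and the values $\nu_p(a)$ at the non-exceptional primes $p\mid R$. The number of classes is $\ll q^{\omega(R)}(\log R)^N\ll R$. We fix one class $\cA$, and write $\nu_p$ and $\Delta$ for the common values of $\nu_p(a)$ and $\Delta_a$ on it.

\section{Applying the determinant method}

In this section we bound $\#\cA$. Set
$$\lambda=\log(160\ell q^2),\qquad\eta=4\sqrt{\lambda/N},\qquad\theta=20\eta N,\qquad k_0=\lceil4\lambda\rceil.$$
Let $D$ be a multiple of $4N$ that is sufficiently large in terms of $d$ and $\ell$; it does not depend on $R$. Let $P=\binom{D+N}{N}$ be the number of monomials of degree at most $D$ in $N$ variables.

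\subsection{Balanced polynomials}

Given $w\in[0,1]^N$, we call a monomial $\xi^\alpha$ of degree at most $D$ {\it $w$-balanced} if
$$\Bigl|\,\sum_iw_i\alpha_i-\frac{D|w|}{N+1}\Bigr|\leq\eta D.$$

\begin{lemma}\label{monomials}
As $D\to\infty$, the following hold uniformly in $w\in[0,1]^N$ and $1\leq k\leq N$.
\begin{itemize}
\item[{\rm(a)}] At most $(2e^{-\lambda}+o(1))P$ of the monomials fail to be $w$-balanced.
\item[{\rm(b)}] At least $(\frac12-o(1))P$ of the monomials have degree less than $(1-\frac k{2N})D$ in the last $N-k$ variables.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\alpha_0=D-|\alpha|$. The points $(\alpha_0,\dots,\alpha_N)/D$ equidistribute in the standard simplex, uniformly over half-spaces. So it suffices to estimate probabilities for a uniform point of the simplex.

(a) We may assume $\eta\leq1$, as otherwise every monomial is balanced. A uniform point is $(E_i/\sum_jE_j)_{0\leq i\leq N}$, where the $E_i$ are independent exponential variables of mean $1$. Put $w_0=0$ and $b_i=\pm(w_i-\frac{|w|}{N+1})-\eta$. We must bound the probability that $\sum b_iE_i\geq0$, for each choice of sign. We have $|b_i|\leq2$ and $\sum b_i=-\eta(N+1)$. With $t=\eta/8$, the probability is at most
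$${\mathbb E}\,e^{t\sum b_iE_i}=\prod_i(1-tb_i)^{-1}\leq\exp\Bigl(t\sum b_i+t^2\sum b_i^2\Bigr)\leq e^{-\eta^2(N+1)/16}\leq e^{-\lambda}.$$

(b) The case $k=N$ is trivial. For $k<N$, the condition is $(\alpha_0+\dots+\alpha_k)/D>\frac k{2N}$. In the limit, the left side is distributed as the $(k+1)$th smallest of $N$ independent uniform points of $[0,1]$. On average $k/2$ of these points lie in $[0,\frac k{2N}]$. By Markov's inequality, the probability that at least $k+1$ of them do is less than $\frac12$.
\end{proof}

Define $w_\infty\in[0,1]^N$ by $L_i=R^{w_{\infty,i}}$. Let $\cS$ be the group of polynomials $F$ with integer coefficients and degree at most $D$ such that
\begin{itemize}
\item for every $h$, the polynomial $F(U_h\xi)$ contains only $w_h$-balanced monomials;
\item for every $\gamma\in\GG$, the polynomial $F(\gamma U'_g\xi)$ contains only $w_\infty$-balanced monomials.
\end{itemize}
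There are $2q$ requirements here, and each excluded monomial imposes at most $[E:\Q]\leq4\ell q$ linear conditions over $\Q$. Since $2q\cdot4\ell q\cdot2e^{-\lambda}=\frac1{10}$, Lemma \ref{monomials}(a) gives
\begin{equation}\label{rankS}
{\rm rank}\,\cS\geq\tfrac78P.
\end{equation}
The group $\cS$ depends on $R$ and $\cA$ only through $g$ and the set of $w_\infty$-balanced monomials. There are finitely many possibilities for these, so $\cS$ has a basis whose members have coefficients $O(1)$.

\subsection{Vectors in a small ball}

\begin{lemma}\label{key}
Let $k_0\leq k\leq N$. Let $\cA'\subset\cA$ be a set such that the points $y_a$, $a\in\cA'$, lie in a ball of radius $\delta=R^{-\theta/k}$. Then the vectors $x_a$, $a\in\cA'$, lie in an algebraic subset of $\C^N$ of dimension less than $k$, defined by equations of degree at most $D$.
\end{lemma}

\begin{proof}
Put $m=(1-\frac k{2N})D$ and $m'=(1-\frac k{4N})D$. Let $\rho$ be $q$ times the number of monomials of degree less than $m'$. As $q(1-\frac k{4N})^N\leq qe^{-k/4}\leq\frac1{160}$, we have $\rho\leq P/100$ for large $D$.

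Form a matrix whose columns are indexed by the members $F$ of our basis of $\cS$, and whose rows are indexed by the pairs $(a,\beta)$ with $a\in\cA'$, $\beta\in\Z_{\geq0}^N$ and $|\beta|<m$. Its entries are the algebraic integers
$$\mbox{coefficient of }z^\beta\mbox{ in }F(x_a+B_az).$$
We claim that this matrix has rank less than $2\rho$. Suppose instead that it has a nonzero minor $\Theta$ of size $2\rho$.

We first estimate $\Theta$ at the finite places. Let $p\mid R$ be non-exceptional, and fix an embedding $\overline\Q\to\overline\Q_p$. For each $a$, Lemma \ref{local} gives an $h$ with $|w_h|=\nu_p$ such that $x_a+B_az=U_h\xi$, where $\xi_i$ is $p^{w_{h,i}}$ times a polynomial in $z$ with integral coefficients. Since $F(U_h\xi)$ contains only $w_h$-balanced monomials, every entry of the matrix has valuation at least $D\nu_p/(N+1)-\eta D$. At all other primes the entries are integral. Taking the norm of $\Theta$, we obtain
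\begin{equation}\label{lower}
\max_\sigma|\sigma(\Theta)|\geq\bigl(\Delta^{D/(N+1)}R^{-\eta D}\bigr)^{2\rho}.
\end{equation}

We next estimate $\Theta$ at the infinite places. For $\gamma\in\GG$, put $\Phi_{F,\gamma}(y)=F(\gamma U'_g\,\diag(L_i)\,y)$. By the definition of $\cS$ and the bound $\prod L_i\ll\Delta$, its coefficients are $O(H)$, where
$$H=\Delta^{D/(N+1)}R^{\eta D}.$$
The centre $y_0$ of our ball is $O(1)$, so
$$\Phi_{F,\gamma}(y)=\sum_\alpha\phi_{\gamma,\alpha}(F)\,(y-y_0)^\alpha\quad\mbox{with}\quad\phi_{\gamma,\alpha}(F)\ll H.$$
Fix $\sigma\in\Gal(\overline\Q/\Q)$. Since $F$ has integer coefficients and $\sigma(B_a)=a_\sigma^{-1}B_a$, the conjugate under $\sigma$ of the entry in row $(a,\beta)$ and column $F$ is the coefficient of $z^\beta$ in
$$\sum_\alpha\phi_{\gamma,\alpha}(F)\,(y_a-y_0+Y_az)^\alpha,\qquad\gamma=a_\sigma^{-1}.$$

Split each row into a main part, coming from the terms with $|\alpha|<m'$, and a remainder. The main parts have entries $O(H)$, and they all lie in the span of the $\rho$ vectors $(\phi_{\gamma,\alpha}(F))_F$ with $\gamma\in\GG$ and $|\alpha|<m'$. The remainders have entries $O(H\delta^{m'-m})$. When we expand $\sigma(\Theta)$ by linearity in the rows, every nonzero term involves at least $\rho$ remainders. As $\delta^{m'-m}=R^{-5\eta D}$, this gives
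$$|\sigma(\Theta)|\ll H^{2\rho}R^{-5\eta D\rho}=\bigl(\Delta^{D/(N+1)}R^{-\eta D}\bigr)^{2\rho}R^{-\eta D\rho}.$$
For large $R$ this contradicts \eqref{lower}, and the claim follows.

Let $I$ be the space of $F\in\cS\otimes\C$ that vanish to order at least $m$ at every $x_a$ with $a\in\cA'$. Since each $B_a$ is nonsingular, $I$ is the kernel of our matrix. By \eqref{rankS} and the claim, $\dim I>\frac34P$. Let $V\subset\C^N$ be the set of points at which every $F\in I$ vanishes to order at least $m$. It contains the $x_a$, and it is defined by equations of degree at most $D$.

Suppose that $\dim V\geq k$. After reordering the coordinates, $V$ projects dominantly onto the first $k$ of them. By Lemma \ref{monomials}(b) and a dimension count, there is a nonzero $F\in I$ of degree less than $m$ in the last $N-k$ variables. A general fibre of the projection $\C^N\to\C^k$ meets $V$. On such a fibre, $F$ has degree less than $m$ and a zero of order at least $m$, so it vanishes identically. Hence $F=0$, a contradiction.
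\end{proof}

\subsection{Proof of Theorem \ref{cocycle}}

We use the following covering bound \cite[Chapter 5]{YC}. Let $V\subset\R^N$ be a real algebraic set of dimension at most $j$, defined by equations of degree at most $D$, and let $0<\delta'\leq\delta$. Then the part of $V$ in any ball of radius $\delta$ can be covered by $O_{N,D}((\delta/\delta')^j)$ balls of radius $\delta'$.

Suppose first that $k_0\leq N$, and put $\delta_k=R^{-\theta/k}$. The points $y_a$, $a\in\cA$, are covered by $O(R^\theta)$ balls of radius $\delta_N$. Let $k_0<k\leq N$. The vectors $x_a$ and $y_a$ are related by an invertible linear map that is the same for all $a\in\cA$. So by Lemma \ref{key}, the points $y_a$ in a ball of radius $\delta_k$ lie in a real algebraic set of dimension at most $k-1$. They are therefore covered by
$$\ll(\delta_k/\delta_{k-1})^{k-1}=R^{\theta/k}$$
balls of radius $\delta_{k-1}$. We iterate down to $\delta_{k_0}$ and apply Lemma \ref{key} once more. It follows that the $x_a$, $a\in\cA$, lie in $O(R^{\theta(1+\log N)})$ algebraic sets, each of bounded degree and of dimension less than $k_0$. If $k_0>N$, the same conclusion holds with the single set $\C^N$.

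Let $V$ be one of these sets, and let $f=(f_1,\dots,f_N)$ be as in Lemma \ref{invariants}. The vector $f(x_a)$ is integral and fixed by Galois, so it lies in $\Z^N$, and it has size $O(R^{4r+1})$. The Zariski closure of $f(V)$ has bounded degree and dimension less than $k_0$, so it contains $O(R^{(4r+1)k_0})$ such points. By B\'ezout's theorem, each fibre of $f$ contains $O(1)$ points at which the Jacobian is nonzero. Since $x_a$ determines $a$, summing over the sets $V$ and the classes $\cA$ of \S\ref{vector} gives
$$\#\cZ(\GG,R)\ll R^{\,1+\theta(1+\log N)+(4r+1)k_0}.$$

Finally, $\theta=80\sqrt{2dr\lambda}$ and $\log N\leq cr$. Also $q\leq(d\ell)^d$, so $\lambda\leq cdr$ and hence $r\lambda\leq cr^{3/2}\sqrt{d\lambda}$. The exponent is thus at most $cr^{3/2}\sqrt{d\lambda}$, which proves Theorem \ref{cocycle}.

\section{Passing to fields}

\subsection{Class groups}

To treat a Galois module such as $\F_p$ with an action of small order, we cannot afford a permutation representation of degree $p$. We pass instead to the Cartier dual, which has a small monomial representation.

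\begin{lemma}\label{selmer}
Let $M$ be a nonzero finite $\Pi_R$-module of exponent $\ell$, generated as a group by a Galois-stable subset $\Omega$ of size $d$. Let $\Gamma$ be the image of $\Pi_R$ in $\Aut(M)$. Then
$$\#H^1(\Pi_R,M)\ll_{|M|}R^{\kappa},\qquad\kappa=c\,(\log2d\ell)^{3/2}\sqrt{d\log(|\Gamma||M|)}.$$
\end{lemma}

\begin{proof}
Inflation is injective on $H^1$, so we may replace $R$ by $\ell R$. Restriction to $\Omega$ identifies $M^*=\Hom(M,\mu_\ell)$ with a group of diagonal $d\times d$ matrices. The action on $\Omega$ identifies $\Gamma$ with a group of permutation matrices that normalizes it. So $\GG=M^*\rtimes\Gamma$ is a Galois-stable subgroup of $\mu_\ell\wr S_d$ of order $|\Gamma||M|$.

Let $\varphi:\Pi_R\to\Gamma$ be the given action. In terms of matrices, $\sigma$ acts on the Cartier dual $M^*$ by $u\mapsto\varphi(\sigma)\sigma(u)\varphi(\sigma)^{-1}$. Hence a cocycle $(u_\sigma)$ of $\Pi_R$ in $M^*$ gives an element $(u_\sigma\varphi(\sigma))$ of $\cZ(\GG,R)$, and
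\begin{equation}\label{dual}
\#H^1(\Pi_R,M^*)\leq\#\cZ(\GG,R).
\end{equation}

We return to $M$ using three theorems from \cite[Chapter I]{Mi}. By Poitou--Tate duality (Theorem 4.10 there), the kernel of
$$H^1(\Pi_R,M)\to\prod_{v\mid R\infty}H^1(\Q_v,M)$$
is dual to a subgroup of $H^2(\Pi_R,M^*)$. The global Euler characteristic formula (Theorem 5.1) gives $\#H^2(\Pi_R,M^*)\leq\#H^1(\Pi_R,M^*)$. The local Euler characteristic formula (Theorem 2.8), with local duality, gives $\#H^1(\Q_v,M)\leq|M|^3$ for finite $v$, and this is clear for $v=\infty$. Therefore
$$\#H^1(\Pi_R,M)\leq|M|^{3(\omega(R)+1)}\,\#H^1(\Pi_R,M^*).$$
The first factor is $O_{|M|}(R)$, so the lemma follows from \eqref{dual} and Theorem \ref{cocycle}.
\end{proof}

If $K/\Q$ is Galois of degree $n$, then a prime with ramification index $e\geq2$ divides $\Disc(K)$ to order at least $n(1-1/e)\geq n/2$. The product $R$ of the ramified primes thus satisfies
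\begin{equation}\label{radical}
R\leq|\Disc(K)|^{2/n}.
\end{equation}

Now let $K$ and $M\neq0$ be as in Theorem \ref{class}, and let $\Pi'\subset\Pi_R$ be the subgroup fixing $K$. By class field theory, $\Hom_\Gamma(\Cl_K,M)$ embeds in $H^1(\Pi',M)^\Gamma$. The inflation-restriction sequence gives
$$\#\Hom_\Gamma(\Cl_K,M)\leq\#H^1(\Pi_R,M)\cdot\#H^2(\Gamma,M).$$
We apply Lemma \ref{selmer} with $\Omega$ the orbit of a generator of $M$, so that $d\leq n$. Together with \eqref{radical}, this proves Theorem \ref{class}.

\subsection{Galois fields}

As in \cite{LO1}, we argue by induction using minimal normal subgroups. We need two consequences of the classification for a nonabelian finite simple group $T$. First, $T$ has a proper subgroup of index at most $|T|^{1/2}$ \cite{Lev}. Second, $|\Out(T)|\leq c\log|T|$, as one reads off from the tables in \cite{Atlas}.

\begin{lemma}\label{step}
Let $G$ have order $n\geq2$, and let $A$ be a minimal normal subgroup. Then
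$$\#\Hom(\Pi_R,G)\ll_n R^{\,c\,n^{1/4}(\log n)^{5/2}}\,\#\Hom(\Pi_R,G/A).$$
\end{lemma}

\begin{proof}
Suppose first that $A$ is abelian. A homomorphism $\Pi_R\to G/A$ makes $A$ into a $\Pi_R$-module. Its lifts to $G$, if there are any, are in bijection with the cocycles of $\Pi_R$ in $A$, so there are at most $|A|\cdot\#H^1(\Pi_R,A)$ of them. Let $\Omega$ be the conjugacy class in $G$ of a nontrivial element of $A$. It is Galois-stable, it generates $A$ by minimality, and
$$|\Omega|\leq\min(|A|,|G/A|)\leq n^{1/2}.$$
By Lemma \ref{selmer}, $\#H^1(\Pi_R,A)\ll_nR^{\,c\,n^{1/4}(\log n)^2}$.

Otherwise $A\cong T^j$ with $T$ nonabelian and simple. Let $T_0$ be a proper subgroup of index at most $|T|^{1/2}$ in the first factor, and let $G$ act on the set of its conjugates. The conjugates contained in any one factor lie in a single orbit of $\Aut(T)$. So their total number satisfies
$$d\leq j\,|\Out(T)|\,[T:T_0]\leq c\,n^{1/2}\log n.$$
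Let $\Gamma\subset S_d$ be the image of $G$. Since $T_0$ is not normal in $T$, the kernel of this action does not contain $A$, and by minimality it meets $A$ trivially. Thus $G$ embeds in $(G/A)\times\Gamma$. Theorem \ref{cocycle} with $\ell=1$ gives $\#\Hom(\Pi_R,\Gamma)\ll_nR^{\,c\,n^{1/4}(\log n)^{5/2}}$, as required.
\end{proof}

We apply Lemma \ref{step} repeatedly. The order of the group drops by a factor of at least $2$ at each step, so the sum of the exponents is bounded by a geometric series. This proves the first assertion of Theorem \ref{main}. There are finitely many groups of order $n$, so by \eqref{radical},
$$N_n^{\Gal}(X)\leq\sum_{|G|=n}\ \sum_{R\leq X^{2/n}}\#\Hom(\Pi_R,G)\ll_nX^{\frac2n\left(1+c\,n^{1/4}(\log n)^{5/2}\right)},$$
which is the second assertion.

\end{document}
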